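\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\N}{\mathbb N}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\D}{\mathcal D}
\newcommand{\PP}{\mathcal P}
\newcommand{\Ent}{\operatorname{Ent}}

\begin{document}

\title{Mean value estimates for Weyl sums in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a decoupling inequality over $\F_q((t))$ that holds in every characteristic, dimension and degree. It determines, up to a factor $N^\epsilon$, the number of solutions of every Parsell--Vinogradov system over $\F_q[t]$. It also gives the sharp discrete restriction exponent for all translation invariant systems of monomials.
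\end{abstract}

\maketitle

\section{Introduction}

Let $\F_q$ be a finite field of characteristic $p$. Put $\K=\F_q((t))$ and $\OO=\F_q[[t]]$, with $|t|=1/q$. Fix an additive character $e$ of $\K$ that is trivial on $\OO$ but not on $t^{-1}\OO$.

An exponent $\alpha\in\N^d$ is \emph{primitive} if one of its entries is prime to $p$. We write $|\alpha|=\alpha_1+\dots+\alpha_d$. A finite set $\D\subset\N^d\setminus\{0\}$ is \emph{admissible} if
\begin{itemize}
\item[(i)] it contains the unit vectors $\mathbf e_1,\dots,\mathbf e_d$;
\item[(ii)] whenever $\alpha\in\D$, $\beta\ne0$ and $p\nmid\prod_j\binom{\alpha_j}{\beta_j}$, we have $\beta\in\D$;
\item[(iii)] whenever $p\alpha\in\D$, we have $\alpha\in\D$.
\end{itemize}
Condition (ii) expresses translation invariance, and the other two are normalizations. The main example is
$$\D_{d,k}=\{\alpha\in\N^d:1\le|\alpha|\le k\}.$$
We fix an admissible $\D$ and an integer $k\ge2$ with $\D\subset\D_{d,k}$, and put $R=|\D|$. The associated manifold is the image of $\OO^d$ under $\Phi(x)=(x^\alpha)_{\alpha\in\D}$.

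Our functions live on the space $V$ of polynomials $P(x)=\sum_{\alpha\in\D}c_\alpha x^\alpha$ with $c_\alpha\in\K$, equipped with Haar measure. Let $V_\OO$ consist of the polynomials with all $c_\alpha\in\OO$, and let $B_a=t^{-a}V_\OO$. Let $\PP_a$ be the partition of $\OO^d$ into the $q^{ad}$ cubes $\theta=\xi+t^a\OO^d$. Define the Hasse derivatives by $P(\xi+y)=\sum_\alpha\partial^{(\alpha)}P(\xi)y^\alpha$. By (ii), only $\alpha\in\D\cup\{0\}$ occur in this sum. The map $P\mapsto(\partial^{(\alpha)}P(\xi))_{\alpha\in\D}$ is unitriangular, with entries in $\F_p[\xi]$. For $\theta\in\PP_a$ and $\xi\in\theta$, the group
$$T_\theta=\{P\in V:|\partial^{(\alpha)}P(\xi)|\le q^{a|\alpha|}\text{ for all }\alpha\in\D\}$$
does not depend on $\xi$, and $B_a\subset T_\theta\subset B_{ka}$. A compactly supported $f:V\to\mathbb C$ is \emph{adapted} to $\theta$ if
$$f(P+Q)=e(Q(\xi))f(P)\qquad(P\in V,\ Q\in T_\theta).$$
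This too is independent of $\xi$. It says that the Fourier support of $f$ lies in the box $\Phi(\xi)+T_\theta^\perp$, which contains $\Phi(\theta)$. A function adapted to a cube is adapted to every larger cube.

For real $s\ge1$ and $2\le r\le2s$, let $D(n)$ be the least constant such that
$$\Big\|\sum_{\Delta\in\PP_n}f_\Delta\Big\|_{2s}^{2s}\le D(n)\Big(\sum_{\Delta\in\PP_n}\|f_\Delta\|_{2s}^r\Big)^{2s/r}$$
whenever each $f_\Delta$ is adapted to $\Delta$. It is finite by the triangle inequality. For $U\subset H\subset[d]=\{1,\dots,d\}$ put
$$\kappa(U,H)=\sum\big\{|\alpha|:\ \alpha\in\D\text{ is supported in }H,\text{ and }p\nmid\alpha_j\text{ for some }j\in U\big\}.$$
Thus $\kappa(H):=\kappa(H,H)$ is the total degree of the primitive exponents supported in $H$. We prove the following decoupling theorem.

\begin{theorem}\label{main}
Let
$$\Gamma=\max_{U\subset H\subset[d]}\Big(s\big(1-\tfrac2r\big)|H|+s|U|-\kappa(U,H)\Big).$$
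Then $D(n)\lesssim_\epsilon q^{n(\Gamma+\epsilon)}$ for every $\epsilon>0$. The exponent $\Gamma$ is optimal in each of the following cases.
\begin{enumerate}
\item $r=2$ and $\D$ is any admissible set.
\item $2\le r\le2s$ and $\D$ is invariant under permutations of the coordinates.
\end{enumerate}
\end{theorem}

Implicit constants may depend on $q,\D,k,s,r$. Logarithms and entropies are to base $q$, except where we write $\ln$.

The main application is Theorem \ref{PV} below. It settles the analogue over $\F_q[t]$ of the conjecture of Parsell, Prendiville and Wooley \cite{PPW}, with no restriction on the characteristic. Over the integers, the decoupling approach to that conjecture began with the work of Bourgain and Demeter \cite{BD} in two dimensions. It was continued in \cite{BDG} and \cite{BDGuo}, completed by Guo and Zhang \cite{GZ}, and extended to further systems in \cite{GZK}.

We build on the central idea of \cite{BD}. A large family of cubes is called transverse if it does not cluster near the zero set of a polynomial of bounded degree. Transverse families satisfy a Brascamp--Lieb inequality, which is combined with $L^2$ orthogonality at many scales. The other families are lower dimensional, and the Bourgain--Guth argument \cite{BG} separates the two cases. From \cite{BDG} we take the use of osculating spaces of all orders. From \cite{GOZZ}, which treats real quadratic forms and relies on \cite{Ma}, we take the use of Brascamp--Lieb inequalities that are not scale invariant.

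When $p\le k$, the transversality condition used in \cite{BDG,GZ,GZK} fails. The derivative of $x_1^p$ vanishes identically, so the line spanned by this polynomial is invisible to every tangent space. Deleting such monomials destroys translation invariance. We therefore keep them, and replace the induction on the degree by a different argument. A single Brascamp--Lieb inequality involves the osculating spaces of all orders at once. Averaging over the frequency scale with weight $da/a^2$ produces exactly the combination that this inequality controls. The inseparable monomials then appear only in the value of its constant.

Section \ref{sec:nt} contains the applications. Sections \ref{sec:bl} and \ref{sec:tr} deal with transversality, and Section \ref{sec:main} proves the multi-scale inequality. The last three sections deduce Theorem \ref{main}. The proof is self-contained.

\section{Number theoretical consequences}\label{sec:nt}

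Let $\A_n$ be the set of polynomials in $\F_q[t]$ of degree less than $n$, and write $N=q^n=|\A_n|$.

\subsection{Parsell--Vinogradov systems}

For an integer $s\ge1$, let $J_s(\D;N)$ count the solutions of
\begin{equation}\label{system}
x_1^\alpha+\dots+x_s^\alpha=y_1^\alpha+\dots+y_s^\alpha\qquad(\alpha\in\D)
\end{equation}
with $x_\nu,y_\nu\in\A_n^d$. The equation indexed by $p\alpha$ is the $p$th power of the one indexed by $\alpha$. So only primitive exponents matter, and for $\D_{j,k}$ their total degree is
$$\kappa_j=j\binom{k+j}{j+1}-pj\binom{\lfloor k/p\rfloor+j}{j+1}.$$

\begin{theorem}\label{PV}
For every finite field $\F_q$, all integers $d,s\ge1$ and $k\ge2$, and every $\epsilon>0$,
$$J_s(\D_{d,k};N)\lesssim_\epsilon N^\epsilon\Big(N^{sd}+\sum_{j=1}^dN^{(2s-1)j+d-\kappa_j}\Big).$$
Each term in the parentheses is a lower bound for $J_s(\D_{d,k};N)$.
\end{theorem}

For $d=1$ and $p>k$ this is due to Wooley \cite[Section 17]{Wo}. He reports there that joint work with Y.-R.~Liu removes the condition $p>k$. We know of no published account of that work, but the case $d=1$ should be credited to them. For $d\ge2$, the best earlier result that we know in arbitrary characteristic is that of Kuo, Liu and Zhao \cite{KLZ}. They obtain the bound $N^{2sd-\kappa_d+\epsilon}$ when $s$ is at least $k+1$ times the number of primitive exponents.

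For example, the cubic system in two dimensions has $O_\epsilon(N^{2s+\epsilon}+N^{4s-\kappa_2+\epsilon})$ solutions for all $s$. Here $\kappa_2=16$, $14$, $20$ for $p=2$, $p=3$, $p\ge5$ respectively. When $p=2$, the second term takes over at $s=8$, while \cite{KLZ} requires $s\ge28$.

We first record the discrete restriction estimate contained in Theorem \ref{main}. It holds for every admissible $\D$ and every real $s\ge1$.

\begin{theorem}\label{restriction}
For all complex numbers $a_x$,
\begin{equation}\label{mean}
\frac1{|B_{kn}|}\int_{B_{kn}}\Big|\sum_{x\in\A_n^d}a_xe(P(x))\Big|^{2s}dP\le D(n)\|a\|_{\ell^r}^{2s}\lesssim_\epsilon N^{\Gamma+\epsilon}\|a\|_{\ell^r}^{2s}.
\end{equation}
\end{theorem}

\begin{proof}
Each $\Delta\in\PP_n$ contains exactly one $x\in\A_n^d$. Since $T_\Delta\subset B_{kn}$, the function $f_\Delta(P)=a_xe(P(x))1_{B_{kn}}(P)$ is adapted to $\Delta$.
\end{proof}

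Let $\kappa^*(U,H)$ be the total degree of the primitive $\alpha\in\D$ that are supported in $H$ and have $\alpha_j\ne0$ for some $j\in U$. It agrees with $\kappa(U,H)$ when $U=\emptyset$ or $U=H$.

\begin{corollary}\label{count}
Let $s\ge1$ be an integer, and put
$$\gamma=\max_{U\subset H\subset[d]}\big(d-|H|+s|H|+s|U|-\kappa(U,H)\big).$$
Define $\gamma^*$ in the same way, with $\kappa^*$ in place of $\kappa$. Then
$$N^{\gamma^*}\le J_s(\D;N)\lesssim_\epsilon N^{\gamma+\epsilon}.$$
\end{corollary}

\begin{proof}
Take $a_x=1$ and $r=2s$ in \eqref{mean}. By orthogonality, the left side counts the solutions of \eqref{system} modulo $t^{kn}$. Both sides of \eqref{system} have degree less than $kn$, so these are true solutions. The upper bound follows, since $\gamma=\Gamma+d$.

For the lower bound, fix $U\subset H$. Give all $2s$ variables the same coordinates outside $H$, and let $x_\nu$ and $y_\nu$ agree in the coordinates in $H\setminus U$. There are $N^{d-|H|+s(|H|-|U|)}$ such choices. By (ii) and (iii), the system now follows from the equations whose exponents are counted in $\kappa^*(U,H)$. The left side of the equation indexed by $\alpha$ takes at most $N^{|\alpha|}$ values. By the Cauchy--Schwarz inequality, there are at least $N^{2s|U|-\kappa^*(U,H)}$ choices for the remaining coordinates.
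\end{proof}

\begin{proof}[Proof of Theorem \ref{PV}]
Suppose that $\D$ is permutation invariant, and let $H\neq\emptyset$. A random subset of $H$ of size $|U|$ contains a given index with probability $|U|/|H|$. Averaging over such subsets gives
\begin{equation}\label{sym}
\kappa(U,H)\ge\frac{|U|}{|H|}\,\kappa(H).
\end{equation}
So the maxima defining $\Gamma$ and $\gamma$ are attained with $U=\emptyset$ or $U=H$, and $\gamma=\gamma^*$. The pairs with $U=\emptyset$ contribute at most $sd$ to $\gamma$, with equality when $H=[d]$. For $\D=\D_{d,k}$, the pair $U=H$ with $|H|=j$ contributes $(2s-1)j+d-\kappa_j$.
\end{proof}

\subsection{Other systems of monomials}

Since $\kappa(U,H)\ge\kappa(U)$, for $r=2$ we have
$$\Gamma=\max_{H\subset[d]}\big(s|H|-\kappa(H)\big).$$
We now check that \eqref{mean}, and hence Theorem \ref{main}, is sharp in the two cases claimed.

Let $a$ be the indicator function of the set of $x\in\A_n^d$ supported in $H$. An element of the additive group generated by the corresponding vectors $\Phi(x)$ is determined by its primitive coordinates. So this group has at most $N^{\kappa(H)}$ elements, and its annihilator in $B_{kn}$ has relative measure at least $N^{-\kappa(H)}$. On the annihilator, the sum in \eqref{mean} equals $N^{|H|}$. Hence
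$$D(n)\ge N^{2s|H|-\kappa(H)-2s|H|/r},$$
which is the term of $\Gamma$ with $U=H$. This settles case (1). Taking $a\equiv1$ and bounding the mean value from below by the $L^2$ mean gives $D(n)\ge N^{sd(1-2/r)}$. Together with \eqref{sym}, this settles case (2).

Corollary \ref{count} also shows that $J_s(\D;N)=N^{2sd-\kappa([d])+o(1)}$ for every admissible $\D$ once $s\ge\kappa([d])$. Indeed, the pair $U=H=[d]$ is then maximal for both $\gamma$ and $\gamma^*$. This improves the range in \cite{KLZ}. For smaller $s$ and nonsymmetric $\D$, we do not always determine the unweighted count. For instance, if $p=3$, $s=4$ and $\D=\{(1,0),(0,1),(1,1),(0,3),(1,3)\}$, then $\gamma^*=8$ and $\gamma=9$.

\section{A Brascamp--Lieb inequality}\label{sec:bl}

We need the inequality for finite $\OO$-modules, in its entropy form (see \cite{CC} for this point of view). For discrete abelian groups, the fact that subgroups give the optimal constant is due to Christ \cite{Ch}, following \cite{BCCT}. We include a proof by a doubling argument of the kind used in \cite{GN}. Write $\Ent$ for Shannon entropy.

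\begin{lemma}\label{BL}
Let $M$ be a finite $\OO$-module, and let $\pi_1,\pi_2,\dots$ be finitely many $\OO$-linear maps defined on $M$. Let $c_0,c_1,\ldots\ge0$. Among all $M$-valued random variables, the functional
$$\Psi(X)=c_0\Ent(X)-\sum_{j\ge1}c_j\Ent(\pi_jX)$$
attains its maximum at the uniform distribution on a submodule.
\end{lemma}

\begin{proof}
By compactness, there is a maximizer $X$ whose entropy is largest among all maximizers. Let $X'$ be an independent copy, let $u\in\OO$ be a unit, and put $Y=X+uX'$. The chain rule gives
\begin{align*}
2\Ent(X)&=\Ent(Y)+\Ent(X\mid Y),\\
2\Ent(\pi_jX)&=\Ent(\pi_jY)+\Ent(\pi_jX\mid\pi_jY)\ge\Ent(\pi_jY)+\Ent(\pi_jX\mid Y).
\end{align*}
Therefore
$$2\Psi(X)\le\Psi(Y)+\sum_y\mathbb P(Y=y)\,\Psi(X\mid Y=y)\le\Psi(Y)+\Psi(X).$$
So $Y$ is also a maximizer, and $\Ent(Y)\le\Ent(X)=\Ent(Y\mid X')$. Thus $Y$ is independent of $X'$. It follows that the law of $X$ is invariant under translation by $u(x-x')$, for all $x,x'$ in its support.

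The units generate $\OO$ additively, so these elements generate a submodule $M'$. The law of $X$ is $M'$-invariant and is supported on one coset of $M'$. Since $\Psi$ is translation invariant, the lemma follows.
\end{proof}

\section{Transversality}\label{sec:tr}

For $1\le l\le k$ and $\xi\in\K^d$, define the jet map
$$\pi_{l,\xi}P=\big(\partial^{(\alpha)}P(\xi)\big)_{\alpha\in\D,\ |\alpha|\le l}\in\K^{R_l},\qquad R_l=|\D\cap\D_{d,l}|.$$
Note that $R_1=d$. If $\xi\in\OO^d$, then $\pi_{l,\xi}$ maps $V_\OO$ onto $\OO^{R_l}$. For a subspace $W\subset V$, let $\rho_l(W)$ be the maximum over $\xi$ of the rank of $\pi_{l,\xi}|_W$. Put $\lambda_1=s+1$ and $\lambda_l=1$ for $2\le l\le k-1$, and let
$$\Lambda=\max_{U\subset[d]}\big(s|U|-\kappa(U,[d])\big)\ge0.$$
The next lemma is where the exponents $\kappa(U,H)$ come from.

\begin{lemma}\label{algebra}
For every subspace $W\subset V$,
\begin{equation}\label{eq:algebra}
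\sum_{l=1}^{k-1}\lambda_l\big(R_l-\rho_l(W)\big)-k(R-\dim W)\le\Lambda.
\end{equation}
\end{lemma}

\begin{proof}
Since $\K$ is infinite, all the maximal ranks are attained at a common point. After translating, we may assume that this point is $0$. Let $V_i\subset V$ be the space of homogeneous polynomials of degree $i$. Let $W_i\subset V_i$ consist of the degree $i$ parts of those $P\in W$ that have no terms of lower degree. Put $g_i=\dim V_i-\dim W_i$. Then $R_l-\rho_l(W)=g_1+\dots+g_l$, so the left side of \eqref{eq:algebra} equals
\begin{equation}\label{eq:graded}
su-\sum_{i=1}^kig_i,\qquad u=d-\rho_1(W).
\end{equation}

The Jacobian matrix of a basis of $W$ has rank $d-u$, both at $0$ and over the field $\K(x)$. By Cramer's rule, there are $u$ polynomial vector fields that annihilate $W$ and are linearly independent at $0$. Let $E\subset\K^d$ be the span of their values at $0$. If $Z$ is one of these fields and $P\in W$ has no terms of degree below $i$, then the degree $i-1$ part of $Z\cdot\nabla P$ is $Z(0)\cdot\nabla P_i$, where $P_i$ is the degree $i$ part of $P$. Hence $v\cdot\nabla$ annihilates $W_i$ for all $v\in E$.

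Choose a basis of $E$ in echelon form. It consists of vectors
$$v^j\in\mathbf e_j+\operatorname{span}\{\mathbf e_{j'}:j'>j\},\qquad j\in U,$$
for some $U\subset[d]$ with $|U|=u$. Let $V_i'\subset V_i$ be spanned by the monomials $x^\alpha$ with $p\nmid\alpha_j$ for some $j\in U$. We claim that $V_i'\cap W_i=0$.

Order $\mathbb Z^d$ lexicographically so that $\mathbf e_1<\dots<\mathbf e_d$. Let $0\ne P\in V_i'$ have leading term $ax^\alpha$, and pick $j\in U$ with $p\nmid\alpha_j$. If $\beta\le\alpha$ and $j'\ge j$, then $\beta-\mathbf e_{j'}\le\alpha-\mathbf e_j$, with equality only when $\beta=\alpha$ and $j'=j$. So the coefficient of $x^{\alpha-\mathbf e_j}$ in $v^j\cdot\nabla P$ is $a\alpha_j\ne0$. This proves the claim.

Thus $g_i\ge\dim V_i'$, and \eqref{eq:graded} is at most $s|U|-\kappa(U,[d])$.
\end{proof}

The following definition is modeled on those in \cite{BD} and \cite{BDGuo}. For a polynomial $G$, let $\|G\|$ be the largest absolute value of a coefficient.

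\begin{definition}
Let $0<\eta<1$ and let $c\ge1$ be an integer. A cube $\tau$ is \emph{$c$-close} to $G$ if $|G(\xi)|<q^{-ckR}\|G\|$ for some $\xi\in\tau$. A family of $m\ge1$ cubes is \emph{$(\eta,c)$-transverse} if, for each nonzero $G\in\K[x_1,\dots,x_d]$ of degree at most $kR$, at most $\eta m$ of the cubes are $c$-close to $G$.
\end{definition}

Replacing each cube by a subcube preserves transversality.

\begin{proposition}\label{transBL}
For each $0<\epsilon<1$ there is $\eta>0$ such that the following holds for all $c\ge1$ and all integers $L\ge L_0(\epsilon,c)$. Let $\tau_1,\dots,\tau_m\in\PP_L$ be $(\eta,c)$-transverse, and let $\xi_\mu\in\tau_\mu$. Put $M=V_\OO/t^LV_\OO$, and let $\pi_{l,\mu}:M\to(\OO/t^L\OO)^{R_l}$ be the reduction of $\pi_{l,\xi_\mu}$. Then every $M$-valued random variable $X$ satisfies
\begin{equation}\label{eq:transBL}
\frac1m\sum_{\mu=1}^m\sum_{l=1}^{k-1}\lambda_l\big(LR_l-\Ent(\pi_{l,\mu}X)\big)-k\big(LR-\Ent(X)\big)\le L(\Lambda+\epsilon).
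\end{equation}
\end{proposition}

\begin{proof}
We begin with a compactness argument. Let $P_1,\dots,P_w$ be part of an $\OO$-basis of $V_\OO$, and let $W$ be their span. For each $l$, the matrix with columns $\pi_{l,\xi}P_1,\dots,\pi_{l,\xi}P_w$ has a minor of order $\rho_l(W)$ that is a nonzero polynomial in $\xi$. Its degree is at most $kR$, and its norm does not change under small perturbations of the $P_\nu$. (A minor of order $0$ is $1$.) The set of all such tuples is compact.

So there is an integer $c_0=c_0(q,\D,k)\ge0$ with the following property. To each such tuple one can assign a $w$-dimensional subspace $W$, not necessarily its span, so that for each $l$ the above matrix has a minor of order $\rho_l(W)$ and of norm at least $q^{-c_0}$.

By Lemma \ref{BL}, we may assume that $X$ is uniform on a submodule $M'\subset M$. There are an $\OO$-basis $P_1,\dots,P_R$ of $V_\OO$ and integers $0\le z_1\le\dots\le z_R\le L$ such that $M'$ is generated by the $t^{z_\nu}P_\nu$. For $0\le y<L$ put $w(y)=\#\{\nu:z_\nu\le y\}$. Then
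$$\log|M'|=\sum_{y=0}^{L-1}w(y).$$
For $0\le w\le R$, let $W^{(w)}$ and $G_{w,l}$ be the subspace and the minors assigned to $P_1,\dots,P_w$. Call $\mu$ exceptional if $\tau_\mu$ is $c$-close to some $G_{w,l}$. There are at most $(R+1)k\eta m$ exceptional indices.

Let $\mu$ be any other index, and put $v=c_0+ckR$. Then $|G_{w,l}(\xi_\mu)|\ge q^{-v}$. By the theory of elementary divisors, the $\OO$-span of $\pi_{l,\xi_\mu}P_1,\dots,\pi_{l,\xi_\mu}P_w$ contains $t^v$ times a direct summand of $\OO^{R_l}$ of rank $\rho_l(W^{(w)})$. Take $w=w(y)$, and note that $t^yP_\nu\in M'$ for $\nu\le w(y)$.

Now filter $\pi_{l,\mu}M'$ by its intersections with the submodules $t^z(\OO/t^L\OO)^{R_l}$. If $y+v<L$, the graded piece at level $z=y+v$ has dimension at least $\rho_l(W^{(w(y))})$ over $\F_q$. Hence
$$\Ent(\pi_{l,\mu}X)=\log|\pi_{l,\mu}M'|\ge\sum_{y=0}^{L-1}\rho_l(W^{(w(y))})-vR.$$
For exceptional $\mu$, the same inequality holds trivially with $LR$ in place of $vR$. Applying Lemma \ref{algebra} for each $y$, we find that the left side of \eqref{eq:transBL} is at most
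$$L\Lambda+(s+k)R\big(v+(R+1)k\eta L\big).$$
Choose $\eta$ small, and then $L$ large.
\end{proof}

Call a subset of $\PP_c$ \emph{thin} if there is a coordinate whose deletion maps its cubes to distinct cubes in $\OO^{d-1}$. When $d=1$, this means that it has at most one element. The real counterpart of the next lemma is \cite[Lemma 5.4]{GZ}. We use Hasse derivatives, because the gradient of $G$ may vanish identically.

\begin{lemma}\label{thin}
If $G\ne0$ has degree at most $kR$, then the cubes in $\PP_c$ that are $c$-close to $G$ can be partitioned into $O(1)$ thin families, uniformly in $G$ and $c$.
\end{lemma}

\begin{proof}
Let $\tau$ be such a cube, and let $\xi$ be its point in $\A_c^d$. Write $G(\xi+t^cy)=\sum_\alpha g_\alpha y^\alpha$. Translation by $\xi$ preserves $\|G\|$, so $\max|g_\alpha|\ge q^{-ckR}\|G\|$. If this maximum were attained only at $\alpha=0$, then $|G|$ would equal $|g_0|$ throughout $\tau$, and $\tau$ would not be $c$-close to $G$. So it is attained at some $\alpha\ne0$.

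Choose $j$ with $\alpha_j>0$, and put $\beta=\alpha-\alpha_j\mathbf e_j$. Since $\beta_j=0$,
$$\sum_{i\ge0}g_{\beta+i\mathbf e_j}z^i=t^{c|\beta|}(\partial^{(\beta)}G)(\xi+t^cz\mathbf e_j).$$
This polynomial in $z$ has a nonconstant coefficient of maximal absolute value. It therefore has a root with $|z|\le1$ in an algebraic closure of $\K$. In other words, the restriction of $\partial^{(\beta)}G$ to the line through $\xi$ in direction $\mathbf e_j$ is nonzero, and it has a root within distance $q^{-c}$ of $\xi_j$.

Group the cubes according to the pair $(\beta,j)$. Within a group, cubes with the same projection determine the same line and disjoint discs on it. So at most $kR$ of them share a projection.
\end{proof}

\section{The main inequality}\label{sec:main}

From now on, $f_\Delta$ denotes a function adapted to $\Delta\in\PP_n$. For a larger cube $\theta$ we write $f_\theta=\sum_{\Delta\subset\theta}f_\Delta$, which is adapted to $\theta$. In particular, $|f_\theta|$ is $T_\theta$-invariant.

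\begin{proposition}\label{key}
Let $\epsilon,\eta,c,L$ be as in Proposition \ref{transBL}, and let $Z\ge0$. There is an integer $A$ such that, for all $n\ge AL$ and all $(\eta,c)$-transverse $\tau_1,\dots,\tau_m\in\PP_L$,
$$\int_V\prod_{\mu=1}^m|f_{\tau_\mu}|^{2s/m}\le q^{-Z}\max_{1\le a\le A}q^{aL(\Lambda+2\epsilon)}\Big(\sum_{\theta\in\PP_{aL}}\|f_\theta\|_{2s}^2\Big)^s.$$
\end{proposition}

\begin{proof}
Let $I$ denote the integral. We may assume that $I>0$. Let $\nu$ be the probability measure with density
$$\varphi=I^{-1}\prod_\mu|f_{\tau_\mu}|^{2s/m}.$$
Let $\E_b$ be the operator that averages over cosets of $B_{bL}$. We will follow the averages $\E_b$ as $b$ increases one step at a time, as in Guth's proof of the multilinear Kakeya inequality \cite{Gu}. All functions below are compactly supported and $B_0$-invariant, so all integrals are finite sums.

\medskip
\noindent\emph{Step 1: entropy at one scale.} Let $b\ge1$, and let $P$ be a random point with law $\nu$. Let $C$ be its coset modulo $B_{(b+1)L}$, and fix a base point $P_C$ in each such coset. Let $X_b\in M$ be the class of $t^{(b+1)L}(P-P_C)$. The pair $(C,X_b)$ describes the coset of $P$ modulo $B_{bL}$. Define
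$$\delta(b)=LR-\Ent(X_b\mid C),\qquad\delta_{l,\mu}(b)=LR_l-\Ent(\pi_{l,\mu}X_b\mid C),$$
and let $\delta_l(b)$ be the average of $\delta_{l,\mu}(b)$ over $\mu$. These numbers lie in $[0,LR]$. Applying Proposition \ref{transBL} conditionally on $C$ gives
\begin{equation}\label{onescale}
\sum_{l=1}^{k-1}\lambda_l\delta_l(b)-k\delta(b)\le L(\Lambda+\epsilon).
\end{equation}
Put $h(b)=\int\log\E_b\varphi\,d\nu$. Given $C$, the probability of the observed value of $X_b$ is $q^{-LR}\E_b\varphi(P)/\E_{b+1}\varphi(P)$. Hence
\begin{equation}\label{h}
h(b)-h(b+1)=\delta(b).
\end{equation}

\medskip
\noindent\emph{Step 2: enlarging the ball.} Let $a\ge1$. Let $F=\sum_\theta F_\theta$, where $\theta$ runs over the cubes of $\PP_{aL}$ inside $\tau_\mu$ and $F_\theta\ge0$ is $T_\theta$-invariant. Assume that $F>0$ on the support of $\nu$. We claim that if $1\le l\le k-1$ and $b+1\le(l+1)a$, then
\begin{equation}\label{inflate}
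\int\log\frac{\E_bF}{\E_{b+1}F}\,d\nu\le\delta_{l,\mu}(b).
\end{equation}

Fix $\theta$ and $\xi\in\theta$. Since $\xi\equiv\xi_\mu\pmod{t^L}$, the map $\pi_{l,\xi}$ reduces to $\pi_{l,\mu}$. It maps $V_\OO$ onto $\OO^{R_l}$, so each element of $\ker\pi_{l,\mu}$ lifts to some $Q\in V_\OO$ with $\pi_{l,\xi}Q=0$. The Hasse derivatives of $t^{-(b+1)L}Q$ at $\xi$ vanish for $1\le|\alpha|\le l$. For $|\alpha|\ge l+1$ they have size at most $q^{(b+1)L}\le q^{aL|\alpha|}$. So $t^{-(b+1)L}Q\in T_\theta$.

Now $\E_bF_\theta$ is invariant under $T_\theta+B_{bL}$. It follows that, on each coset $C$, the function $\E_bF$ depends only on $\pi_{l,\mu}X_b$. As a function of this variable, $g=q^{-LR_l}\E_bF/\E_{b+1}F$ is a probability distribution on $(\OO/t^L\OO)^{R_l}$. By Gibbs' inequality, the expected value of $\log g$ is at most $-\Ent(\pi_{l,\mu}X_b\mid C)$. This proves \eqref{inflate}.

\medskip
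\noindent\emph{Step 3: orthogonality.} For $1\le b\le A$ put
$$S_{\mu,b}=\sum_{\theta\in\PP_{bL},\ \theta\subset\tau_\mu}|f_\theta|^2,\qquad\sigma(b)=\frac1m\sum_\mu\int\log S_{\mu,b}\,d\nu.$$
These functions are positive on the support of $\nu$, and $\E_bS_{\mu,b}=S_{\mu,b}$.

Let $b<A$. For $\theta\in\PP_{(b+1)L}$, the function $f_\theta$ transforms under $B_{(b+1)L}$ by the character $Q\mapsto e(Q(\xi))$, where $\xi\in\theta$. By (i), distinct cubes give distinct characters. Hence $\E_{b+1}S_{\mu,b}=S_{\mu,b+1}$. Using \eqref{inflate} with $a=b$ and $l=1$, we get $\sigma(b)-\sigma(b+1)\le\delta_1(b)$.

The definition of $\varphi$ gives $\log I=s\sigma(1)-h(1)$. Together with \eqref{h}, this shows that for $1\le a\le A$,
\begin{equation}\label{orth}
\log I\le s\sigma(a)-h(ka)+s\sum_{b=1}^{a-1}\delta_1(b)-\sum_{b=1}^{ka-1}\delta(b).
\end{equation}

\medskip
\noindent\emph{Step 4: passing to $L^{2s}$.} Fix $1\le a\le A$. For $\theta\in\PP_{aL}$ put $\omega_\theta=\|f_\theta\|_{2s}^2$, and let $\omega=\sum_\theta\omega_\theta$. Define
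$$F_\mu=\sum_{\theta\subset\tau_\mu,\ \omega_\theta\ne0}\omega_\theta^{1-s}|f_\theta|^{2s}.$$
Then $\int F_\mu\le\omega$, and H\"older's inequality gives $S_{\mu,a}^s\le\omega^{s-1}F_\mu$. Also $\E_aF_\mu=F_\mu$. Apply \eqref{inflate} for $a\le b<ka$, each time with $l=\lfloor b/a\rfloor$. This yields
$$s\sigma(a)\le(s-1)\log\omega+\sum_{b=a}^{ka-1}\delta_{\lfloor b/a\rfloor}(b)+\frac1m\sum_\mu\int\log\E_{ka}F_\mu\,d\nu.$$
By Jensen's inequality,
$$\int\log\E_{ka}F_\mu\,d\nu-h(ka)\le\log\int\frac{\E_{ka}F_\mu}{\E_{ka}\varphi}\,d\nu\le\log\int F_\mu\le\log\omega.$$
Inserting these bounds in \eqref{orth}, we obtain
\begin{equation}\label{eacha}
I\le q^{\Sigma(a)}\Big(\sum_{\theta\in\PP_{aL}}\|f_\theta\|_{2s}^2\Big)^s,
\end{equation}
where
$$\Sigma(a)=s\sum_{b=1}^{a-1}\delta_1(b)+\sum_{b=a}^{ka-1}\delta_{\lfloor b/a\rfloor}(b)-\sum_{b=1}^{ka-1}\delta(b).$$

\medskip
\noindent\emph{Step 5: choosing the scale.} The terms of $\Sigma(a)$ belong to different scales $b$, so \eqref{onescale} does not apply to them directly. We average over $1\le a\le A$ with the weight $w(a)=\frac1{a(a+1)}$. For real $0<y\le z$, telescoping gives
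$$\sum_{y<a\le z}w(a)=\frac1y-\frac1z+O(y^{-2}).$$
Fix $b\le A$. We compute the total weight that each term at scale $b$ receives in $\sum_aw(a)\Sigma(a)$, up to an error $O(b^{-2}+A^{-1})$.
\begin{itemize}
\item In the first sum, $\delta_1(b)$ occurs for $b<a\le A$. It receives weight $s/b$.
\item In the second sum, $\delta_l(b)$ occurs for $\frac b{l+1}<a\le\frac bl$. It receives weight $1/b$, for each $1\le l\le k-1$.
\item In the third sum, $\delta(b)$ occurs for $\frac bk<a\le A$. It receives weight $-k/b$.
\end{itemize}
A scale with $A<b<kA$ occurs only for $a>A/k$, so it receives weight $O(A^{-1})$. All the $\delta$'s are $O(L)$, so the errors add up to $O(L)$. By \eqref{onescale},
\begin{align*}
\sum_{a=1}^Aw(a)\Sigma(a)&=\sum_{b=1}^A\frac1b\Big(\sum_{l=1}^{k-1}\lambda_l\delta_l(b)-k\delta(b)\Big)+O(L)\\
&\le L(\Lambda+\epsilon)\ln A+O(L).
\end{align*}
On the other hand, $\sum_{a\le A}w(a)\le1$ and $\sum_{a\le A}aw(a)=\ln A+O(1)$. Therefore
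$$\sum_{a=1}^Aw(a)\big(\Sigma(a)+Z-aL(\Lambda+2\epsilon)\big)\le-\epsilon L\ln A+O(L)+Z.$$
The implicit constant does not depend on $n$, the cubes or the functions. Choose $A$ so that the right side is negative. Then $\Sigma(a)\le aL(\Lambda+2\epsilon)-Z$ for some $a\le A$, and \eqref{eacha} completes the proof.
\end{proof}

\section{Rescaling}\label{sec:resc}

\begin{lemma}\label{rescale}
For $0\le a\le n$,
$$\Big(\sum_{\theta\in\PP_a}\|f_\theta\|_{2s}^r\Big)^{2s/r}\le D(n-a)\Big(\sum_{\Delta\in\PP_n}\|f_\Delta\|_{2s}^r\Big)^{2s/r}.$$
\end{lemma}

\begin{proof}
Let $\theta=\xi+t^a\OO^d$, and put $P^\theta(y)=P(\xi+t^ay)-P(\xi)$. By (ii), the map $P\mapsto P^\theta$ is a linear automorphism of $V$. For $\Delta\subset\theta$, it sends $T_\Delta$ onto $T_{\Delta'}$, where $\Delta'=t^{-a}(\Delta-\xi)\in\PP_{n-a}$. So the function defined by $g_{\Delta'}(P^\theta)=e(-P(\xi))f_\Delta(P)$ is adapted to $\Delta'$. Applying the definition of $D(n-a)$ and changing variables back, we get
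$$\|f_\theta\|_{2s}^r\le D(n-a)^{r/2s}\sum_{\Delta\subset\theta}\|f_\Delta\|_{2s}^r.$$
Now sum over $\theta$.
\end{proof}

For $j\in[d]$, the set $\D_j=\{\alpha\in\D:\alpha_j=0\}$ is admissible in $d-1$ variables. Let $D^-(c)\ge1$ be the largest of the decoupling constants of the sets $\D_j$ at level $c$. When $d=1$, put $D^-(c)=1$.

\begin{lemma}\label{project}
Let $\Theta\subset\PP_c$ be thin, and let $g_\tau$ be adapted to $\tau$ for each $\tau\in\Theta$. Then
$$\Big\|\sum_{\tau\in\Theta}g_\tau\Big\|_{2s}^{2s}\le D^-(c)\Big(\sum_{\tau\in\Theta}\|g_\tau\|_{2s}^r\Big)^{2s/r}.$$
\end{lemma}

\begin{proof}
The case $d=1$ is trivial. Otherwise, let $j$ be the deleted coordinate. Write $V=V'\oplus V''$, where $V'$ is spanned by the monomials with exponents in $\D_j$ and $V''$ by the others. For fixed $P''\in V''$, the function $P'\mapsto g_\tau(P'+P'')$ on $V'$ is adapted to the projection of $\tau$. These projections are distinct, so we may decouple on $V'$. Then integrate in $P''$ and use Minkowski's inequality in $L^{2s/r}$.
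\end{proof}

\section{Linear versus multilinear decoupling}\label{sec:bg}

We now run the Bourgain--Guth argument. The repeated removal of zero sets follows \cite{BDGuo} and \cite{GZ}.

\begin{proposition}\label{BG}
Let $0<\eta<1$, $c\ge1$ and $n\ge L\ge kc$. Then $f=\sum_{\Delta\in\PP_n}f_\Delta$ satisfies
$$\|f\|_{2s}^{2s}\le C_\eta c^{2s}D^-(c)\Big(\sum_{\tau\in\PP_c}\|f_\tau\|_{2s}^r\Big)^{2s/r}+C_L\max\int_V\prod_{\mu=1}^m|f_{\tau_\mu}|^{2s/m}.$$
The maximum is over all $(\eta,c)$-transverse families $\{\tau_1,\dots,\tau_m\}\subset\PP_L$, and is $0$ if there are none. The constant $C_\eta$ does not depend on $c$, $L$ or $n$, and $C_L$ does not depend on $n$.
\end{proposition}

\begin{proof}
Fix a coset $B$ of $B_{kc}$, and write $\|\cdot\|_B$ for the norm in $L^{2s}(B)$. Put $\mathcal M=\max_{\tau\in\PP_c}\|f_\tau\|_B$, and let $\mathcal C$ consist of the $\tau\in\PP_c$ with $\|f_\tau\|_B\ge q^{-cd}\mathcal M$. The other cubes together contribute at most $\mathcal M$ to $\|f\|_B$.

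If $\mathcal C$ is nonempty and not $(\eta,c)$-transverse, then more than $\eta|\mathcal C|$ of its cubes are $c$-close to a single polynomial. Remove them and repeat. After $O(c/\eta)$ steps, the remaining family $\mathcal C'$ is empty or transverse.

By Lemma \ref{thin}, the removed cubes form $O(c/\eta)$ thin families. Since $T_\tau\subset B_{kc}$, the function $1_Bf_\tau$ is adapted to $\tau$. So Lemma \ref{project} gives
\begin{equation}\label{narrow}
\Big\|\sum_{\tau\notin\mathcal C'}f_\tau\Big\|_B^{2s}\lesssim_\eta c^{2s}D^-(c)\Big(\sum_{\tau\in\PP_c}\|f_\tau\|_B^r\Big)^{2s/r}.
\end{equation}

Suppose that $\mathcal C'$ has $m\ge1$ elements. Inside each $\tau\in\mathcal C'$, choose a cube $\tau'\in\PP_L$ with $\|f_{\tau'}\|_B\ge q^{-Ld}\|f_\tau\|_B$. The resulting cubes $\tau_1,\dots,\tau_m$ are transverse. Each $|f_{\tau_\mu}|$ is constant on $B$, because $B_{kc}\subset B_L\subset T_{\tau_\mu}$. Hence
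\begin{equation}\label{broad}
\Big\|\sum_{\tau\in\mathcal C'}f_\tau\Big\|_B^{2s}\le(q^{cd}\mathcal M)^{2s}\le q^{2s(2c+L)d}\int_B\prod_{\mu=1}^m|f_{\tau_\mu}|^{2s/m}.
\end{equation}

Now sum over $B$. For \eqref{narrow}, use Minkowski's inequality in $\ell^{2s/r}$. For \eqref{broad}, note that there are at most $2^{q^{Ld}}$ families of cubes in $\PP_L$.
\end{proof}

\section{The proof of Theorem \ref{main}}\label{sec:proof}

Optimality was proved in Section \ref{sec:nt}. We prove the upper bound by induction on $d$. Fix $0<\epsilon<1$.

The exponent for $\D_j$ is given by the same maximum as $\Gamma$, restricted to the sets $H$ with $j\notin H$. So it is at most $\Gamma$, and the induction hypothesis gives
$$D^-(c)\lesssim_\epsilon q^{c(\Gamma+\epsilon)}.$$
For $d=1$ this holds simply because $\Gamma\ge0$.

We choose the parameters in the following order. Take $\eta$ from Proposition \ref{transBL}. Take $c$ so large that
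$$C_\eta c^{2s}D^-(c)\le\tfrac12q^{c(\Gamma+2\epsilon)}.$$
Take $L\ge\max(kc,L_0(\epsilon,c))$, and then $Z\ge0$ with $C_Lq^{-Z}\le\frac12$. Finally, take $A$ from Proposition \ref{key}.

Let $n\ge AL$. By H\"older's inequality,
$$\Big(\sum_{\theta\in\PP_{aL}}\|f_\theta\|_{2s}^2\Big)^s\le q^{aLds(1-2/r)}\Big(\sum_{\theta\in\PP_{aL}}\|f_\theta\|_{2s}^r\Big)^{2s/r}.$$
The terms with $H=[d]$ in the definition of $\Gamma$ show that $ds(1-\frac2r)+\Lambda\le\Gamma$. Combining Propositions \ref{BG} and \ref{key} with Lemma \ref{rescale}, we conclude that
$$D(n)\le\tfrac12q^{c(\Gamma+2\epsilon)}D(n-c)+\tfrac12\max_{1\le a\le A}q^{aL(\Gamma+2\epsilon)}D(n-aL).$$
Thus, for $n\ge AL$, the quantity $q^{-n(\Gamma+2\epsilon)}D(n)$ does not exceed the largest of its earlier values. It is therefore bounded in $n$. Since $\epsilon$ was arbitrary, the theorem follows. \qed

\begin{thebibliography}{99}

\bibitem{BCCT} J. Bennett, A. Carbery, M. Christ and T. Tao, \emph{Finite bounds for H\"older--Brascamp--Lieb multilinear inequalities}, Math. Res. Lett. 17 (2010), 647--666.

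\bibitem{BD} J. Bourgain and C. Demeter, \emph{Mean value estimates for Weyl sums in two dimensions}, J. Lond. Math. Soc. 94 (2016), 814--838.

\bibitem{BDGuo} J. Bourgain, C. Demeter and S. Guo, \emph{Sharp bounds for the cubic Parsell--Vinogradov system in two dimensions}, Adv. Math. 320 (2017), 827--875.

\bibitem{BDG} J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. 184 (2016), 633--682.

\bibitem{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011), 1239--1295.

\bibitem{CC} E. Carlen and D. Cordero-Erausquin, \emph{Subadditivity of the entropy and its relation to Brascamp--Lieb type inequalities}, Geom. Funct. Anal. 19 (2009), 373--405.

\bibitem{Ch} M. Christ, \emph{The optimal constants in H\"older--Brascamp--Lieb inequalities for discrete Abelian groups}, preprint, 2013.

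\bibitem{GN} Y. Geng and C. Nair, \emph{The capacity region of the two-receiver Gaussian vector broadcast channel with private and common messages}, IEEE Trans. Inform. Theory 60 (2014), 2087--2104.

\bibitem{GOZZ} S. Guo, C. Oh, R. Zhang and P. Zorin-Kranich, \emph{Decoupling inequalities for quadratic forms}, arXiv:2011.09451.

\bibitem{GZ} S. Guo and R. Zhang, \emph{On integer solutions of Parsell--Vinogradov systems}, Invent. Math. 218 (2019), 1--81.

\bibitem{GZK} S. Guo and P. Zorin-Kranich, \emph{Decoupling for moment manifolds associated to Arkhipov--Chubarikov--Karatsuba systems}, Adv. Math. 360 (2020), 106889.

\bibitem{Gu} L. Guth, \emph{A short proof of the multilinear Kakeya inequality}, Math. Proc. Cambridge Philos. Soc. 158 (2015), 147--153.

\bibitem{KLZ} W. Kuo, Y.-R. Liu and X. Zhao, \emph{Multidimensional Vinogradov-type estimates in function fields}, Canad. J. Math. 66 (2014), 844--873.

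\bibitem{Ma} D. Maldague, \emph{Regularized Brascamp--Lieb inequalities and an application}, arXiv:1904.06450.

\bibitem{PPW} S. T. Parsell, S. M. Prendiville and T. D. Wooley, \emph{Near-optimal mean value estimates for multidimensional Weyl sums}, Geom. Funct. Anal. 23 (2013), 1962--2024.

\bibitem{Wo} T. D. Wooley, \emph{Nested efficient congruencing and relatives of Vinogradov's mean value theorem}, Proc. Lond. Math. Soc. 118 (2019), 942--1016.

\end{thebibliography}

\end{document}
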